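\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumptions}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\sP}{\mathcal P}
\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\smallskip}

\title[On the vanishing viscosity limit of $N$-player games]{On the Vanishing Viscosity Limit of $N$-Player Games and Hamilton-Jacobi Equations in the Wasserstein Space}
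\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when first order mean field games describe large closed-loop games with small idiosyncratic noise. For $N$ players with controls in a compact convex set $A$ and viscosity $\eps_N\to0$, the answer depends on $\kappa=\lim\eps_N\log N$. First, for every $\kappa\in[0,\infty]$, we characterize the deterministic limits of approximate Nash equilibria by an incentive inequality. This inequality is built on a viscosity solution of a nonconvex first order Hamilton-Jacobi equation in the Wasserstein space, and it interpolates between a folk theorem and the mean field game. Second, we prove that all limit points, random or not, are weak mean field equilibria as soon as $\kappa\ge T\,\mathrm{diam}(A)^2/4$, and that this constant is optimal.

No monotonicity is assumed. We also obtain the vanishing viscosity limit of the Nash system with quadratic Hamiltonian when $\eps_N\log N\to\infty$.
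\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This work concerns an $N$-player differential game in which the population grows and the idiosyncratic noise vanishes at the same time. Player $i$ steers the state
\begin{equation}\label{dyn}
dX^i_t=\alpha^i_t\,dt+\sqrt{2\eps}\,dW^i_t,\qquad \alpha^i_t\in A\subset\R^d,
\end{equation}
observes the past trajectories of all the players, and minimizes
\begin{equation}\label{cost}
J^i=\E\Big[\int_0^TL(X^i_t,\alpha^i_t,m^{N,i}_t)\,dt+g(X^i_T,m^{N,i}_T)\Big],\qquad m^{N,i}_t=\frac1{N-1}\sum_{j\ne i}\delta_{X^j_t}.
\end{equation}
As $N\to\infty$ and $\eps=\eps_N\to0$, Nash equilibria are expected to approach the first order mean field game (MFG) of \cite{LL,HMC},
\[
-\partial_tu+H(x,\nabla u,m_t)=0,\qquad \partial_tm-\operatorname{div}\big(m\,D_pH(x,\nabla u,m_t)\big)=0,\qquad u(T)=g(\cdot,m_T),
\]
where $H(x,p,\mu)=\max_{b\in A}\{-b\cdot p-L(x,b,\mu)\}$.

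For players who cooperate, the small noise limit is understood. Ceccherini Silberstein and Tonon \cite{CT} proved that solutions of semilinear Hamilton-Jacobi equations (HJEs) in the Wasserstein space converge at the rate $\sqrt\eps$ to the solution of the first order HJE, even for nonconvex Hamiltonians. Their proof is a comparison argument. It has no counterpart for Nash equilibria, which solve a system.

We show that the conclusion does not carry over to games either. The limit depends on how fast the noise disappears, through the number
\[
\kappa=\lim_{N\to\infty}\eps_N\log N\in[0,\infty].
\]
The MFG is the correct limit when $\kappa$ is large. When $\kappa$ is small, other limits appear. They are governed by the nonconvex HJE
\begin{equation}\label{HJ}
-\partial_tw+H(x,\nabla_xw,\mu)-\int_{\R^d}\sigma_A\big(\partial_\mu w(t,x,\mu,y)\big)\,d\mu(y)=0,\qquad w(T)=g,
\end{equation}
on $[0,T]\times\R^d\times\sP_2(\R^d)$, where $\sigma_A(z)=\max_{a\in A}a\cdot z$. Apart from the extra variable $x$, this is a first order equation of the kind studied in \cite{CT}.

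\subsection{Overview on the existing literature}
The passage from $N$ players to the mean field model has been approached from several directions.

\begin{itemize}
\item \emph{The cooperative problem.} Here the value function is characterized by a comparison principle \cite{Ber,DS,BL}. Rates in $N$ are known at fixed or degenerate noise \cite{Mun,CDJM}, and the rate in $\eps$ is given in \cite{CT}.

\item \emph{Open-loop equilibria.} If players do not react to each other, limits of equilibria are weak MFG equilibria \cite{La16,Fi}. For first order games, see Fischer and Silva \cite{FS}.

\item \emph{Closed-loop equilibria under monotonicity.} A smooth solution of the master equation yields convergence of the Nash system \cite{CDLL}. Cirant and Redaelli \cite{CiR} treat the joint limit $N\to\infty$, $\eps\to0$ under semimonotonicity conditions.

\item \emph{Closed-loop equilibria at fixed noise.} Lacker \cite{La20} proved, without monotonicity, that limits of approximate closed-loop equilibria are weak MFG equilibria. Extensions are in \cite{LLF,Dj}. The proofs compare a deviation with the equilibrium by Girsanov's theorem, so they need nondegenerate noise, and their constants blow up as $\eps\to0$.

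\item \emph{Threats.} In differential games, trigger strategies sustain all individually rational outcomes \cite{Ko,BCR}. Cardaliaguet and Rainer \cite{CR} used them in an ergodic game to produce limits that are not MFG equilibria. In the theory of repeated games, noisy observation is known to make small players negligible \cite{FLP,AS}.
\end{itemize}

To our knowledge, the boundary between the last two regimes has not been located for differential games, and the limits along this boundary have not been described.

\subsection{Our main results and contributions}
The precise definitions are in Sections \ref{s:setting} and \ref{s:value}. The set $A$ is compact and convex, $L$ and $g$ are bounded and Lipschitz, and $L$ is convex in the control. A law $Q$ on paths is \emph{attainable} if it is the limit in probability of the empirical measures of a sequence of closed-loop $o(1)$-Nash equilibria.

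\begin{itemize}
\item[(1)] \textbf{Two value functions.}
The function $w(t,x,\mu)$ is the cost that a hostile crowd with distribution $\mu$ can impose on one player at $x$. We show that it is a viscosity solution of \eqref{HJ}.

The function $v^Q(t,x,r)$ is the value of a game between one player and a supervisor, while the crowd follows $Q$. The supervisor prescribes a control $a_s$ and the player answers with $b_s$, subject to the budget
\[
\frac14\int|b_s-a_s|^2\,ds\le r.
\]
At any time the player may quit and pay $w$.

\item[(2)] \textbf{Characterization of the limits.}
Let $m^Q_s$ be the time marginals of $Q$, and let $(\sF_t)$ be the canonical filtration.

\smallskip\noindent\textbf{Theorem \ref{t:main}.} \emph{Let $\eps_N\to0$ and $\eps_N\log N\to\kappa\in[0,\infty]$. Then $Q$ is attainable if and only if, for every $t$ and $Q$-almost surely,}
\[
\E_Q\Big[\int_t^TL(\gamma_s,\dot\gamma_s,m^Q_s)\,ds+g(\gamma_T,m^Q_T)\,\Big|\,\sF_t\Big]\le v^Q(t,\gamma_t,\kappa).
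\]

For $\kappa=0$ the right-hand side can be replaced by $w(t,\gamma_t,m^Q_t)$, which gives a folk theorem. For $\kappa\ge\kappa_*:=T\,\mathrm{diam}(A)^2/4$ the condition says that $Q$ is an MFG equilibrium. In between, it defines a nested family of equilibrium concepts.

\item[(3)] \textbf{The sharp threshold.}
Above $\kappa_*$ we can describe all limit points, including random ones.

\smallskip\noindent\textbf{Theorem \ref{t:weak}.} \emph{If $\kappa\ge\kappa_*$, the empirical measures of any sequence of closed-loop $o(1)$-Nash equilibria are tight, and every limit in law is a weak equilibrium of the first order MFG.}
\smallskip

The constant is optimal for every $A$ and $T$. Proposition \ref{p:sharp} gives a game with a unique MFG equilibrium in which another law is attainable for each $\kappa<\kappa_*$. Thus no polynomial rate $\eps_N=N^{-\lambda}$ is slow enough to justify the first order model for approximate equilibria in general.

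\item[(4)] \textbf{The Nash system.}
For the quadratic Hamiltonian the controls are unbounded. Theorem \ref{t:nash} shows that the equilibria given by the Nash system converge, along subsequences, to weak equilibria of the first order MFG whenever $\eps_N\log N\to\infty$. It needs neither monotonicity nor gradient bounds uniform in $N$.
\end{itemize}

The mechanism is the following. The noise changes the costs only by $O(\sqrt\eps)$, but it limits what the players can learn about each other. An obedient player appears to have spent an energy $r$ on disobedience with probability about $e^{-r/\eps}$. Among $N$ players, all energies below $\eps\log N$ therefore occur by chance. A deviation with less energy is invisible, and one with more energy can be attributed to its author. Below the threshold the population cannot punish collectively, but it can still make its prescriptions unfavorable to a suspect. This is the role of the supervisor in $v^Q$.

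Two ingredients are borrowed. The orthogonality of the Girsanov densities of different players is Lacker's idea \cite{La20}, and tracking the constants in his argument already suggests the scale $1/\log N$. We make the estimate sharp by a truncated second moment computation, as for the random energy model \cite{De} and in sparse signal detection \cite{IS}. The final punishment is a classical trigger strategy \cite{Ko,BCR}. The budget game, and the matching of the two directions for every $\kappa$, appear to be new.

For $\kappa<\kappa_*$, our characterization covers deterministic limits of approximate equilibria only. Remark \ref{r:exact} shows, in a variant of the model, that exact equilibria can undergo a transition at the same scale. We do not know whether this can happen for the solution of the Nash system with a uniformly convex Hamiltonian.

\subsection{Structure of the paper}
Section \ref{s:setting} contains the hypotheses and the notions of equilibrium. In Section \ref{s:value} we construct $w$ and $v^Q$. Section \ref{s:lemmata} collects the probabilistic estimates, and Section \ref{s:limit} contains the proofs of the limit theorems.

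\section{The $N$-Player Game and the Mean Field Game}\label{s:setting}

\subsection{Main hypotheses}
Except in Subsection \ref{ss:nash}, we work under the following conditions.

\begin{assumption}\label{a:main}
\begin{itemize}
\item[a)] $A\subset\R^d$ is compact and convex, with diameter $D>0$. The initial law $m_0$ has compact support.
\item[b)] $L:\R^d\times A\times\sP_2(\R^d)\to\R$ and $g:\R^d\times\sP_2(\R^d)\to\R$ are bounded and Lipschitz, where $\sP_2(\R^d)$ carries the distance $W_2$. Moreover, $L$ is convex in its second variable.
\item[c)] $\eps=\eps_N>0$ satisfies $\eps_N\to0$ and $\eps_N\log N\to\kappa\in[0,\infty]$.
\end{itemize}
\end{assumption}

We set $\kappa_*=TD^2/4$ and fix $a_0\in A$. The letter $C$ denotes constants that depend only on $d,T,A,m_0,L,g$.

Let $\sC=C([0,T];\R^d)$, with canonical filtration $(\sF_t)$. For $Q\in\sP(\sC)$, $m^Q_t$ is the law of $\gamma_t$ and $Q^t$ is the law of the path stopped at $t$. Let $\Gamma\subset\sC$ be the compact set of Lipschitz paths with $\gamma_0\in\operatorname{supp}m_0$ and $\dot\gamma\in A$ a.e., and let $\sQ=\{Q\in\sP(\Gamma):m^Q_0=m_0\}$. The cost from time $t$ on is
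\[
K_t(\gamma,Q)=\int_t^TL(\gamma_s,\dot\gamma_s,m^Q_s)\,ds+g(\gamma_T,m^Q_T).
\]
Since $L$ is convex in the control, $K_t$ is lower semicontinuous on $\Gamma\times\sP(\Gamma)$.

\subsection{Closed-loop equilibria}
Let $\Omega=\sC^N$, with coordinates $X^1,\dots,X^N$ and canonical filtration $(\sG_t)$. A \emph{strategy} is a progressively measurable map $[0,T]\times\Omega\to A$. By Girsanov's theorem, a profile $\alpha=(\alpha^1,\dots,\alpha^N)$ of strategies determines a unique law $\Pb^\alpha$ on $\Omega$ under which the $X^i_0$ are i.i.d.\ with law $m_0$ and \eqref{dyn} holds with independent $(\sG_t)$-Brownian motions $W^i$.

When player $i$ replaces $\alpha^i$ by $\beta$, we write $\Pb^{i,\beta}$ for the law and $J^i(\beta;\alpha)$ for his cost \eqref{cost}. We set $J^i(\alpha)=J^i(\alpha^i;\alpha)$. The profile $\alpha$ is an \emph{$\eta$-Nash equilibrium} if $J^i(\alpha)\le J^i(\beta;\alpha)+\eta$ for all $i$ and $\beta$.

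To a profile $\alpha$ we attach the \emph{nominal} paths and measures
\begin{equation}\label{nominal}
Y^j_t=X^j_0+\int_0^t\alpha^j_s\,ds,\qquad \bQ^N=\frac1N\sum_{j=1}^N\delta_{Y^j},\qquad \mu_t=\frac1N\sum_{j=1}^N\delta_{Y^j_t}.
\end{equation}
These are adapted functions on $\Omega$, and we keep the same functions when a player deviates. Almost surely, $Y^j\in\Gamma$.

\begin{defn}
A law $Q\in\sQ$ is \emph{attainable} if there are $\eta_N\to0$ and $\eta_N$-Nash equilibria of the $N$-player games with viscosity $\eps_N$, under which $\frac1N\sum_j\delta_{X^j}\to Q$ in probability in $\sP(\sC)$.
\end{defn}

\subsection{Mean field equilibria}

\begin{defn}
A law $Q\in\sQ$ is an \emph{MFG equilibrium} if $Q$-a.e.\ $\gamma$ minimizes $K_0(\cdot,Q)$ among the paths of $\Gamma$ that start at $\gamma_0$.

A random element $\bQ$ of $\sQ$ is a \emph{weak equilibrium} if, for every Borel map $b:[0,T]\times\R^d\times\sP(\sC)\to A$,
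\begin{equation}\label{weak}
\E\int K_0(\gamma,\bQ)\,d\bQ(\gamma)\le\E\int K_0\Big(x+\int_0^{\cdot}b(s,x,\bQ^s)\,ds,\ \bQ\Big)\,dm_0(x).
\end{equation}
\end{defn}

In a weak equilibrium the flow may be random, and a player can react to its past. This is the first order analogue of the notion in \cite{La20}. By measurable selection, a deterministic weak equilibrium is an MFG equilibrium.

\section{The Two Value Functions}\label{s:value}

We construct both functions as limits of discrete games, in the manner of Fleming \cite{Fl}. Throughout, $h=T/n$ with $n$ a power of $2$, and $t_k=kh$. A time is \emph{dyadic} if it belongs to one of these grids.

\subsection{The discrete games}
For $\mu\in\sP_2(\R^d)$ and $s>0$, the measures that the crowd can reach in time $s$ form the set
\[
R_s(\mu)=\big\{(y+sa)_\#\pi:\ \pi\in\sP(\R^d\times A)\text{ has first marginal }\mu\big\}.
\]
By gluing, $R_s$ is $1$-Lipschitz for the Hausdorff distance associated with $W_2$. By gluing and the convexity of $A$, $R_s(R_{s'}(\mu))=R_{s+s'}(\mu)$. We define $w_h(T,\cdot,\cdot)=g$ and
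\begin{equation}\label{wh}
w_h(t_k,x,\mu)=\sup_{\nu\in R_h(\mu)}\ \min_{b\in A}\big\{hL(x,b,\mu)+w_h(t_{k+1},x+hb,\nu)\big\}.
\end{equation}

Now fix $Q\in\sQ$, and write $m_t=m^Q_t$ and $c(a,b)=\frac14|b-a|^2$. For $r\in[0,\infty]$ we define $v_h(T,x,r)=g(x,m_T)$ and
\begin{align}
v_h(t_k,x,r)&=\min\Big\{w_h(t_k,x,m_{t_k}),\ \max_{a\in A}\Theta_k(x,r,a)\Big\},\label{vh}\\
\Theta_k(x,r,a)&=\min_{b\in A,\ hc(a,b)\le r}\big\{hL(x,b,m_{t_k})+v_h\big(t_{k+1},x+hb,r-hc(a,b)\big)\big\}.\label{theta}
\end{align}
The choice $b=a$ is always admissible. The constraint set in \eqref{theta} depends continuously on $(a,r)$, and the functions involved are continuous by the next lemma. Hence the minima and maxima are attained, and we choose Borel optimizers.

We also use the best response value $u(t,x)=\min\{K_t(\gamma,Q):\gamma_t=x,\ \dot\gamma\in A\}$ and its discrete version, given by $u_h(T,x)=g(x,m_T)$ and
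\[
u_h(t_k,x)=\min_{b\in A}\{hL(x,b,m_{t_k})+u_h(t_{k+1},x+hb)\}.
\]
For $\gamma\in\Gamma$, set $\ell_k(\gamma)=hL\big(\gamma_{t_k},h^{-1}(\gamma_{t_{k+1}}-\gamma_{t_k}),m_{t_k}\big)$ for $k<n$, and $\ell_n(\gamma)=g(\gamma_T,m_T)$. Jensen's inequality gives
\begin{equation}\label{jensen}
\sum_{l\ge k}\ell_l(\gamma)\le K_{t_k}(\gamma,Q)+Ch,\qquad |u_h-u|\le Ch.
\end{equation}

\subsection{Regularity and convergence}

\begin{lem}\label{l:reg}
The following properties hold uniformly in $h$ and $Q$.
\begin{itemize}
\item[(a)] $w_h$ is bounded and Lipschitz in $(t_k,x,\mu)$, and $v_h$ is bounded and Lipschitz in $(t_k,x)$.
\item[(b)] $v_h$ is nonincreasing in $r$, and $|v_h(t_k,x,r)-v_h(t_k,x,r')|\le C|\sqrt r-\sqrt{r'}|$ for finite $r,r'$.
\item[(c)] $v_h\ge u_h$, with equality when $r\ge\kappa_*$.
\item[(d)] If $h'<h$, then $w_h\le w_{h'}+Ch$ and $v_h\le v_{h'}+Ch$ on the grid of step $h$.
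\end{itemize}
\end{lem}

\begin{proof}
(a) Boundedness, the Lipschitz bounds in $x$ and $\mu$, and monotonicity in $r$ follow by backward induction. The Lipschitz bound for $w_h$ in time then follows from \eqref{wh}. Taking $b=a$ in \eqref{theta} gives $v_h(t_k,x,r)\le v_h(t_{k+1},x,r)+Ch$. Conversely, both terms in \eqref{vh} are at least $v_h(t_{k+1},x,r)-Ch$, because $v_h\le w_h$ and $v_h$ is nonincreasing in $r$.

(b) We show by backward induction that, for $\theta\in[0,1]$,
\[
v_h(t_k,x,\theta^2r)\le v_h(t_k,x,r)+C_1(1-\theta)\sqrt{r(T-t_k)}.
\]
Given $a$, let $b$ be optimal in $\Theta_k(x,r,a)$, and let $e=hc(a,b)$. The control $b'=a+\theta(b-a)$ lies in $A$, uses the energy $\theta^2e$, and satisfies $h|b-b'|=2(1-\theta)\sqrt{he}$. Therefore
\[
\Theta_k(x,\theta^2r,a)-\Theta_k(x,r,a)\le(1-\theta)\Big(C\sqrt{he}+C_1\sqrt{(r-e)(T-t_{k+1})}\Big).
\]
If $C_1\ge C$, the Cauchy-Schwarz inequality closes the induction.

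(c) Since $m_{t_{k+1}}\in R_h(m_{t_k})$, induction gives $w_h(t_k,x,m_{t_k})\ge u_h(t_k,x)$, and then $v_h\ge u_h$. If $r\ge D^2(T-t_k)/4$, the budget constraint is inactive at all remaining steps, so equality holds.

(d) Let $t$ and $s\le T-t$ be multiples of $h'$, and let $\nu=(y+sa)_\#\pi\in R_s(\mu)$. Iterate \eqref{wh} for $w_{h'}$ along the measures $(y+lh'a)_\#\pi$, and replace the resulting controls by their average. By convexity,
\begin{equation}\label{dpp1}
w_{h'}(t,x,\mu)\ge\min_{b\in A}\big\{sL(x,b,\mu)+w_{h'}(t+s,x+sb,\nu)\big\}-Cs^2.
\end{equation}
Taking $s=h$ and using backward induction, we get $w_h\le w_{h'}+Ch$.

For $v$, let $a$ be optimal in \eqref{vh} at $(t_k,x,r)$. Iterate the recursion for $v_{h'}$ over $[t_k,t_{k+1})$, always with this $a$. If the minimum in \eqref{vh} is attained by $w_{h'}$ at one of these steps, then
\[
v_{h'}(t_k,x,r)\ge w_{h'}(t_k,x,m_{t_k})-Ch\ge v_h(t_k,x,r)-Ch.
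\]
Otherwise we obtain controls with average $\bar b$ and total energy between $hc(a,\bar b)$ and $r$. By convexity and monotonicity in $r$,
\[
v_{h'}(t_k,x,r)\ge hL(x,\bar b,m_{t_k})+v_{h'}\big(t_{k+1},x+h\bar b,r-hc(a,\bar b)\big)-Ch^2.
\]
Backward induction gives $v_{h'}(t_k)\ge v_h(t_k)-Ch-Ch(T-t_k)$.
\end{proof}

By (d), $w_h$ and $v_h$ converge at dyadic times as $h\to0$. By (a), the limits extend to all times as Lipschitz functions, which we call $w$ and $v=v^Q$. They inherit (a) and (b). Moreover $v\ge u$, with equality for $r\ge\kappa_*$, and
\begin{equation}\label{below}
w_h\le w+Ch,\qquad v_h\le v+Ch.
\end{equation}
The convergence is uniform on compact sets. In particular,
\begin{equation}\label{omega}
\omega(h):=\max_k\sup_{\gamma\in\Gamma}\Big(|v_h-v|(t_k,\gamma_{t_k},\kappa)+|w_h-w|(t_k,\gamma_{t_k},m_{t_k})\Big)\longrightarrow0.
\end{equation}

\subsection{Viscosity property}
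Let $\xi\in\sP_2(\R^{2d})$ have first marginal $\mu$, and let $t<T$. As in \cite{CT}, we say that $(q,p,\xi)$ belongs to the strong subdifferential of $w$ at $(t,x,\mu)$ if
\[
w\big(t',x',(y+y')_\#\vartheta\big)\ge w(t,x,\mu)+q(t'-t)+p\cdot(x'-x)+\int z\cdot y'\,d\vartheta+o\big(|t'-t|+|x'-x|+\|y'\|_{L^2(\vartheta)}\big)
\]
for the laws $\vartheta\in\sP_2(\R^{3d})$ of $(y,z,y')$ whose $(y,z)$-marginal is $\xi$. The strong superdifferential is defined by the reverse inequality.

\begin{prop}
The function $w$ is a viscosity solution of \eqref{HJ}. That is, $w(T)=g$, and
\[
-q+H(x,p,\mu)-\int\sigma_A(z)\,d\xi(y,z)
\]
is nonnegative on the strong subdifferential and nonpositive on the strong superdifferential.
\end{prop}

\begin{proof}
Passing to the limit in \eqref{dpp1} and using continuity in time, we see that $w$ satisfies \eqref{dpp1} for all $t$, $s$ and $\nu\in R_s(\mu)$. Take $\nu=(y+sa(z))_\#\xi$, where $a(z)$ is a Borel maximizer of $a\cdot z$ over $A$. Insert the subdifferential inequality, divide by $s$ and let $s\to0$. This gives the first assertion.

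Keeping $b$ fixed in \eqref{wh} and using \eqref{below}, we obtain for every $b\in A$
\[
w(t,x,\mu)\le sL(x,b,\mu)+\sup_{\nu\in R_s(\mu)}w(t+s,x+sb,\nu)+Cs^2.
\]
Glue the plan that defines $\nu$ with $\xi$, and use $z\cdot a\le\sigma_A(z)$. The superdifferential inequality yields $0\le L(x,b,\mu)+q+p\cdot b+\int\sigma_A\,d\xi$, which is the second assertion.
\end{proof}

\subsection{Definition of $\kappa$-equilibria}

\begin{defn}
A law $Q\in\sQ$ is a \emph{$\kappa$-equilibrium} if, for every $t\in[0,T]$,
\begin{equation}\label{IC}
\E_Q\big[K_t(\gamma,Q)\,\big|\,\sF_t\big]\le v^Q(t,\gamma_t,\kappa)\qquad Q\text{-a.s.}
\end{equation}
\end{defn}

It suffices to check \eqref{IC} at dyadic times. Indeed, one can approximate $t$ from the right and condition on $\sF_t$.

\begin{prop}\label{p:extreme}
The set of $\kappa$-equilibria is nonincreasing in $\kappa$ and contains the MFG equilibria. For $\kappa\ge\kappa_*$ it coincides with the set of MFG equilibria. A law $Q$ is a $0$-equilibrium if and only if
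\begin{equation}\label{folk}
\E_Q\big[K_t(\gamma,Q)\,\big|\,\sF_t\big]\le w(t,\gamma_t,m^Q_t)\qquad Q\text{-a.s., for every }t.
\end{equation}
\end{prop}

\begin{proof}
Monotonicity follows from Lemma \ref{l:reg}(b). In an MFG equilibrium, $K_t(\gamma,Q)=u(t,\gamma_t)\le v(t,\gamma_t,\kappa)$ almost surely. If $\kappa\ge\kappa_*$, then \eqref{IC} at $t=0$ reads $\E_Q[K_0\,|\,\sF_0]\le u(0,\gamma_0)$. Since $K_0\ge u(0,\gamma_0)$, almost every path is optimal.

As $v\le w$, \eqref{IC} implies \eqref{folk}. Conversely, assume \eqref{folk} and set $M_k=\E_Q[\sum_{l\ge k}\ell_l\,|\,\sF_{t_k}]$. By \eqref{jensen} and \eqref{omega} with $\kappa=0$,
\[
M_k\le w_h(t_k,\gamma_{t_k},m_{t_k})+Ch+\omega(h).
\]
We also have $M_k=\E_Q[\ell_k+M_{k+1}\,|\,\sF_{t_k}]$, and an average over the next velocity is at most the maximum over $a\in A$. Backward induction in \eqref{vh}, with $r=0$, gives $M_k\le v_h(t_k,\gamma_{t_k},0)+Ch+\omega(h)$. Letting $h\to0$ yields \eqref{IC} at dyadic times.
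\end{proof}

\section{Auxiliary Estimates and Lemmata}\label{s:lemmata}

The first lemma allows us to compute the costs as if there were no noise.

\begin{lem}\label{l:noise}
Let $\alpha$ be a profile, let $\beta$ be a strategy of player $i$, and set $Z_t=X^i_0+\int_0^t\beta_s\,ds$. Then
\[
\E^{i,\beta}\sup_{t\le T}\Big(|X^i_t-Z_t|+W_2(m^{N,i}_t,\mu_t)\Big)\le C\big(\sqrt\eps+N^{-1/2}\big),\qquad
\E^\alpha\,W_1\Big(\frac1N\sum_j\delta_{X^j},\bQ^N\Big)\le C\sqrt\eps.
\]
\end{lem}

\begin{proof}
Under $\Pb^{i,\beta}$ we have $X^i-Z=\sqrt{2\eps}\,W^i$, and $X^j-Y^j=\sqrt{2\eps}\,W^j$ for $j\ne i$. The nominal states lie in a fixed ball, so removing one atom changes $\mu_t$ by at most $CN^{-1/2}$ in $W_2$. Doob's inequality concludes the proof.
\end{proof}

The next result is the key estimate. It says that a deviation with energy below $\kappa$, made by a player chosen at random, does not change the law of the whole system.

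\begin{lem}[Invisible deviations]\label{l:invisible}
Let $0\le r<\kappa$. For each $N$, let $\alpha$ be a profile and let $\beta^1,\dots,\beta^N$ be strategies such that
\[
\frac14\int_0^T|\beta^i_s-\alpha^i_s|^2\,ds\le r\qquad\text{for every }i.
\]
Set $\Lambda^i=d\Pb^{i,\beta^i}/d\Pb^\alpha$. Then, for any $\sG_0$-measurable weights $\chi_i\in[0,1]$,
\[
\E^\alpha\Big|\frac1N\sum_{i=1}^N\chi_i(\Lambda^i-1)\Big|\longrightarrow0.
\]
The same holds for strategies with values in $\R^d$ that are bounded for each $N$.
\end{lem}

\begin{proof}
The density process is $\Lambda^i_t=\exp(M^i_t-\frac12\langle M^i\rangle_t)$, where
\[
M^i_t=\frac1{\sqrt{2\eps}}\int_0^t(\beta^i_s-\alpha^i_s)\cdot dW^i_s,\qquad \langle M^i\rangle_T\le\frac{2r}{\eps},
\]
and the $W^i$ are the $\Pb^\alpha$-Brownian motions. Fix $\lambda\in(0,1)$ with $\lambda\kappa>r$. Let $\zeta_i$ be the first time at which $\Lambda^i_t=N^\lambda$, and let $\hat\Lambda^i=\Lambda^i_{T\wedge\zeta_i}$.

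The stopped martingales are bounded by $N^\lambda$. They are orthogonal, since they are driven by independent Brownian motions. As $\E^\alpha(\hat\Lambda^i)^2\le N^\lambda\E^\alpha\hat\Lambda^i=N^\lambda$, we get
\[
\E^\alpha\Big|\frac1N\sum_i\chi_i(\hat\Lambda^i-1)\Big|^2\le N^{\lambda-1}.
\]
Next, $\E^\alpha|\Lambda^i-\hat\Lambda^i|\le2\,\Pb^{i,\beta^i}(\zeta_i\le T)$. Under $\Pb^{i,\beta^i}$, the process $\log\Lambda^i_t-\frac12\langle M^i\rangle_t$ is a martingale with quadratic variation $\langle M^i\rangle$. For large $N$, Doob's inequality gives
\[
\Pb^{i,\beta^i}(\zeta_i\le T)\le\frac{2r/\eps}{(\lambda\log N-r/\eps)^2}=\frac{2r\eps}{(\lambda\eps\log N-r)^2}\longrightarrow0.\qedhere
\]
\end{proof}

The last two lemmas connect the $N$-player game with the discrete games.

\begin{lem}\label{l:step}
Fix $N$, an $\eta$-Nash equilibrium $\alpha$, and $\rho>0$. For all small $h$ there is an $(\eta+\rho)$-Nash equilibrium $\hat\alpha$ that is constant on each interval $[t_k,t_{k+1})$ and satisfies $\|\Pb^{\hat\alpha}-\Pb^\alpha\|_{TV}\le\rho$.
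\end{lem}

\begin{proof}
On $[t_k,t_{k+1})$, let $\hat\alpha^j$ be the average of $\alpha^j$ over $[t_{k-1},t_k]$, and set $\hat\alpha^j=a_0$ on $[0,h)$. As $h\to0$, $\int_0^T|\hat\alpha^j-\alpha^j|^2dt$ tends to $0$ boundedly at every point of $\Omega$.

For fixed $N$, the densities of the laws of all profiles with respect to the driftless law are bounded in $L^2$. Hence this convergence holds in expectation, uniformly over all profiles. By Girsanov's theorem and Pinsker's inequality, replacing $\alpha$ by $\hat\alpha$ changes $\Pb^\alpha$ and each $\Pb^{i,\beta}$ by $o(1)$ in total variation, uniformly in $\beta$. Since the costs are bounded and $L$ is Lipschitz, $J^i(\alpha)$ and $J^i(\beta;\alpha)$ also change by $o(1)$.
\end{proof}

\begin{lem}\label{l:sample}
Fix $h$ and a ball $B\subset\R^d$. There is a sequence $\rho_N\to0$ with the following property. For all $y_1,\dots,y_N\in B$ and $\nu\in R_h(\frac1N\sum_j\delta_{y_j})$, there are $a^1,\dots,a^N\in A$ such that $W_2(\frac1N\sum_j\delta_{y_j+ha^j},\nu)\le\rho_N$.
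\end{lem}

\begin{proof}
Let $\pi$ be a plan that defines $\nu$, and draw the $a^j$ independently from the conditional laws $\pi(\cdot\,|\,y_j)$. The random measure $\frac1N\sum_j\delta_{y_j+ha^j}$ has mean $\nu$, and the mass it gives to any set has variance at most $1/N$. Partitioning $B+hA$ into finitely many small cells shows that its expected distance to $\nu$ tends to zero uniformly.
\end{proof}

\section{The Vanishing Viscosity Limit}\label{s:limit}

\subsection{Characterization of the attainable laws}

\begin{thm}\label{t:main}
Suppose that Assumptions \ref{a:main} hold. A law $Q\in\sQ$ is attainable if and only if it is a $\kappa$-equilibrium.
\end{thm}

Note that the definition of attainability fixes the sequence $(\eps_N)$. The theorem shows that the set of attainable laws depends on this sequence only through $\kappa$.

\begin{proof}[Proof of necessity]
Let $\alpha=\alpha^N$ be $\eta_N$-Nash equilibria whose empirical measures converge to $Q$, and write $m_t=m^Q_t$. By Lemma \ref{l:step}, we may assume that $\alpha$ is constant on the intervals of a grid of step $h=h_N\to0$. By Lemma \ref{l:noise}, $\bQ^N\to Q$ in probability. Consequently the bounded function $\Delta=\sup_{s\le T}W_2(\mu_s,m_s)$ on $\Omega$ satisfies $\E^\alpha\Delta\to0$.

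Fix a dyadic time $t<T$ and a set $B\in\sF_t$ with $Q(\partial B)=0$. Fix also $r\in[0,\kappa)$ if $\kappa>0$, and take $r=0$ if $\kappa=0$. Let $N$ be so large that $t$ is a grid time.

\step{Step 1: The deviation.}

We define a strategy $\beta^i$ for each player. It coincides with $\alpha^i$ before time $t$, and also after $t$ if $Y^i\notin B$. Suppose that $Y^i\in B$, and set
\[
Z_s=X^i_0+\int_0^s\beta^i,\qquad r_k=r-\frac14\int_0^{t_k}|\beta^i-\alpha^i|^2.
\]
Let $\tau$ be the first grid time $t_k\ge t$ at which $v_h(t_k,Z_{t_k},r_k)=w_h(t_k,Z_{t_k},m_{t_k})$. This equality always holds at time $T$.
\begin{itemize}
\item If $t\le t_k<\tau$, then on $[t_k,t_{k+1})$ the player uses the minimizer in $\Theta_k(Z_{t_k},r_k,\alpha^i_{t_k})$.
\item If $t_k\ge\tau$, he uses the minimizer in \eqref{wh} at $(t_k,Z_{t_k},\mu_{t_k})$, for $\nu=\mu_{t_{k+1}}$.
\end{itemize}
The measure $\mu_{t_{k+1}}$ belongs to $R_h(\mu_{t_k})$ and is known at time $t_k$, because $\alpha$ is constant on the interval. So $\beta^i$ is a strategy. On $\{Y^i\in B\}$, summing the one-step inequalities gives
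\begin{align*}
\sum_{t\le t_k<\tau}hL(Z_{t_k},\beta^i_{t_k},m_{t_k})+w_h(\tau,Z_\tau,m_\tau)&\le v_h(t,Y^i_t,r),\\
\sum_{\tau\le t_k<T}hL(Z_{t_k},\beta^i_{t_k},\mu_{t_k})+g(Z_T,\mu_T)&\le w_h(\tau,Z_\tau,\mu_\tau).
\end{align*}
By \eqref{below} and the Lipschitz bounds, it follows that on $\{Y^i\in B\}$
\begin{equation}\label{devcost}
\int_t^TL(Z_s,\beta^i_s,\mu_s)\,ds+g(Z_T,\mu_T)\le v(t,Y^i_t,r)+Ch+C\sup_{s\le\tau}W_2(\mu_s,m_s).
\end{equation}

\step{Step 2: The crowd does not react before $\tau$.}

Set $\tau=T$ on $\{Y^i\notin B\}$. Let $\tilde\beta^i$ equal $\beta^i$ before $\tau$ and $\alpha^i$ from $\tau$ on. Its energy is at most $r$, and it induces the same law as $\beta^i$ on $\sG_\tau$. Hence
\begin{equation}\label{noreact}
\frac1N\sum_i\E^{i,\beta^i}\sup_{s\le\tau}W_2(\mu_s,m_s)\le\frac1N\sum_i\E^{i,\tilde\beta^i}\Delta=\E^\alpha\Delta+o(1)\longrightarrow0.
\end{equation}
The equality follows from Lemma \ref{l:invisible}, since $\Delta$ does not depend on $i$. If $r=0$, then $\tilde\beta^i=\alpha^i$ and the lemma is not needed.

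\step{Step 3: Conclusion.}

The strategies $\alpha^i$ and $\beta^i$, and the laws they induce, agree up to time $t$ and on $\{Y^i\notin B\}$. The inequality $J^i(\alpha)\le J^i(\beta^i;\alpha)+\eta_N$ therefore reduces to the costs incurred after $t$ on $\{Y^i\in B\}$. We average it over $i$ and use Lemma \ref{l:noise}, \eqref{devcost} and \eqref{noreact}. This gives
\[
\E^\alpha\int_B\big(K_t(\gamma,Q)-v(t,\gamma_t,r)\big)\,d\bQ^N(\gamma)\le o(1).
\]
The integrand, multiplied by $\one_B$, is bounded on $\Gamma$ and lower semicontinuous at $Q$-a.e.\ point. Thus
\[
\int_B\big(K_t(\gamma,Q)-v(t,\gamma_t,r)\big)\,dQ(\gamma)\le0.
\]
The sets $B\in\sF_t$ with $Q(\partial B)=0$ form an algebra that generates $\sF_t$. So \eqref{IC} holds with $r$ in place of $\kappa$. If $\kappa>0$, we let $r\uparrow\kappa$ and use Lemma \ref{l:reg}(b) and (c).
\end{proof}

\begin{proof}[Proof of sufficiency]
Let $Q$ be a $\kappa$-equilibrium, and write $m_k=m^Q_{t_k}$. Fix $h=T/n$ and $\delta>0$. We construct a profile $\alpha$ that is constant on the grid intervals.

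\step{Step 1: Scores and planned velocities.}

The observed velocity and the \emph{score} of player $j$ are
\[
\hat b^j_k=\frac{X^j_{t_{k+1}}-X^j_{t_k}}h,\qquad S^j_k=\sum_{l<k}h\,c(\alpha^j_{t_l},\hat b^j_l).
\]
If $j$ does not deviate, the vectors $G^j_{k+1}=\sqrt{h/(2\eps)}\,(\hat b^j_k-\alpha^j_{t_k})$ are the normalized increments of $W^j$. Then $2S^j_n/\eps$ has the chi-square law with $nd$ degrees of freedom, whatever the other players do. For $\theta\in(0,1)$ and $s>0$, it follows that
\begin{equation}\label{chi}
\Pb(S^j_n>s)\le(1-\theta)^{-nd/2}e^{-\theta s/\eps}.
\end{equation}

By disintegration there are Borel maps $F_k$ with the following property. If $\xi_0\sim m_0$ and $G_1,\dots,G_n$ are independent standard Gaussian vectors, independent of $\xi_0$, then the recursion $\xi_k=F_k(\xi_0,\dots,\xi_{k-1},G_k)$ produces the law of $(\gamma_{t_0},\dots,\gamma_{t_n})$ under $Q$. We can arrange that $\xi_k-\xi_{k-1}\in hA$ for all values of the arguments.

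Each player draws his path with the noise of the next one. With indices modulo $N$, set
\[
\xi^j_0=X^j_0,\qquad \xi^j_k=F_k(\xi^j_0,\dots,\xi^j_{k-1},G^{j+1}_k).
\]
The variable $\xi^j_k$ is $\sG_{t_k}$-measurable. The \emph{planned velocities} are $a^j_0=a_0$ and $a^j_k=(\xi^j_k-\xi^j_{k-1})/h$ for $k\ge1$. A player who follows them tracks $\xi^j$ with a delay of one step.

\step{Step 2: The strategies.}

We say that the \emph{alarm} is on at time $t_k$ if $\max_jS^j_k>\kappa+\delta$. The scores are nondecreasing, so the alarm then stays on. The control $\alpha^j_{t_k}$ is given by three rules.
\begin{itemize}
\item[(a)] If the alarm is off and $S^j_k\le\delta$, it is the planned velocity $a^j_k$.
\item[(b)] If the alarm is off and $S^j_k>\delta$, it is the maximizer of $\Theta_k(X^j_{t_k},\kappa+\delta-S^j_k,\cdot)$.
\item[(c)] If the alarm is on, let $j^*$ be the smallest index among the players who first raised it. Then $(\alpha^1_{t_k},\dots,\alpha^N_{t_k})$ is a Borel maximizer, over $(z^1,\dots,z^N)\in A^N$, of
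\[
\min_{b\in A}\Big\{hL(X^{j^*}_{t_k},b,\mu_{t_k})+w_h\Big(t_{k+1},X^{j^*}_{t_k}+hb,\frac1N\sum_j\delta_{Y^j_{t_k}+hz^j}\Big)\Big\}.
\]
\end{itemize}
Together with Step 1, these rules define $\alpha$ recursively as a function of the observed history.

\step{Step 3: The behavior of the crowd under a deviation.}

Fix a player $i$ and a strategy $\beta$, and work under $\Pb^{i,\beta}$. From now on, $o(1)$ denotes a number or a random variable whose $L^1$ norm tends to zero as $N\to\infty$, for fixed $h$ and $\delta$, uniformly in $i$ and $\beta$. We drop the index $i$ and write $X_k=X^i_{t_k}$, $\xi_k=\xi^i_k$ and $\mu_k=\mu_{t_k}$. Let $\bar b_k\in A$ be the average of $\beta$ over $[t_k,t_{k+1}]$. Then $\hat b_k=\bar b_k+o(1)$ and $X_{k+1}=X_k+h\bar b_k+o(1)$.

Let $\sigma$ be the first $k$ with $S_k>\delta$, and let $\tau$ be the first $k$ with $S_k>\kappa+\delta$. Each is set equal to $n$ if there is no such $k$. They are stopping times for $(\sG_{t_k})$, and $\sigma\le\tau$.

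Let $E$ be the event that $S^j_n\le\kappa+\delta$ for all $j\ne i$. If $\kappa=\infty$, then $E=\Omega$. Otherwise, choose $\theta<1$ with $\theta(\kappa+\delta)>\kappa$. Since $\log N=(\kappa+o(1))/\eps$, \eqref{chi} and a union bound give $\Pb^{i,\beta}(E^c)=o(1)$. On $E$ the alarm is off before $t_\tau$, and if $\tau<n$ it is raised at $t_\tau$ with $j^*=i$.

By \eqref{chi}, the fraction of players $j\ne i$ with $S^j_n>\delta$ is $o(1)$. On $E$, each of the remaining players $j\ne i$ follows rule (a) until $t_\tau$, so $|Y^j_{t_k}-\xi^j_k|\le Ch$ for $k\le\tau$. The sequences $\xi^j$ with $j\ne i-1$ are i.i.d., with the law of $(\gamma_{t_k})_k$ under $Q$. By the law of large numbers,
\begin{equation}\label{crowd}
\max_{k\le\tau}W_2(\mu_k,m_k)\le Ch+o(1)\qquad\text{on }E.
\end{equation}

\step{Step 4: Lower bound for the cost of the deviation.}

Set $\lambda_k=hL(X_k,\bar b_k,\mu_k)$ for $k<n$, and $\lambda_n=g(X_n,\mu_n)$. By Lemma \ref{l:noise} and Jensen's inequality,
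\begin{equation}\label{Jlow}
J^i(\beta;\alpha)\ge\E^{i,\beta}\sum_{k=0}^n\lambda_k-Ch-o(1).
\end{equation}
We estimate the sum on $E$, in three parts.

For $\tau\le k<n$, rule (c) and Lemma \ref{l:sample} give
\[
w_h(t_k,X_k,\mu_k)\le\lambda_k+w_h(t_{k+1},X_{k+1},\mu_{k+1})+o(1).
\]
Summing and using \eqref{crowd}, we get
\begin{equation}\label{phase3}
\sum_{k\ge\tau}\lambda_k\ge w_h(t_\tau,X_\tau,m_\tau)-Ch-o(1).
\end{equation}

For $\sigma\le k<\tau$, rule (b) applies. Write $a=\alpha^i_{t_k}$ and $r_k=\kappa+\delta-S_k\ge0$. Suppose first that $k+1<\tau$, and let $b'$ be the projection of $\hat b_k$ onto $A$. Then $b'=\bar b_k+o(1)$, and $hc(a,b')\le hc(a,\hat b_k)$. Hence $r_k-hc(a,b')\ge r_{k+1}\ge0$. So $b'$ is admissible in $\Theta_k(X_k,r_k,a)$, and monotonicity in $r$ gives
\[
v_h(t_k,X_k,r_k)\le hL(X_k,\bar b_k,m_k)+v_h(t_{k+1},X_{k+1},r_{k+1})+o(1).
\]
For $k=\tau-1$ we use instead
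\[
v_h(t_k,X_k,r_k)\le w_h(t_k,X_k,m_k)\le\lambda_k+w_h(t_\tau,X_\tau,m_\tau)+Ch+o(1).
\]
We sum these inequalities and use \eqref{crowd}, \eqref{phase3} and $r_\sigma\le\kappa$. The result is
\begin{equation}\label{phase2}
\sum_{k\ge\sigma}\lambda_k\ge v_h(t_\sigma,X_\sigma,\kappa)-Ch-o(1).
\end{equation}
If $\sigma=\tau$, this follows directly from \eqref{phase3}, because $v_h\le w_h$.

For $k<\sigma$, rule (a) applies. Since $S_{\sigma-1}\le\delta$, the Cauchy-Schwarz inequality gives
\[
\sum_{k<\sigma}h\,|\bar b_k-a^i_k|\le2\sqrt{T\delta}+Dh+o(1).
\]
Therefore $|X_k-\xi_k|\le C(h+\sqrt\delta)+o(1)$ for $k\le\sigma$. Write $\ell_k=\ell_k(\xi)$, which makes sense because $\ell_k(\gamma)$ involves only the values of $\gamma$ on the grid. The delay of one step costs $O(h)$ in total, so
\begin{equation}\label{phase1}
\sum_{k<\sigma}\lambda_k\ge\sum_{k<\sigma}\ell_k-C(h+\sqrt\delta)-o(1).
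\end{equation}
All these sums are bounded, so the event $E^c$ contributes $o(1)$. Combining \eqref{Jlow}, \eqref{phase2} and \eqref{phase1}, we obtain
\begin{equation}\label{Jlow2}
J^i(\beta;\alpha)\ge\E^{i,\beta}\Big[\sum_{k<\sigma}\ell_k+v_h(t_\sigma,\xi_\sigma,\kappa)\Big]-C(h+\sqrt\delta)-o(1).
\end{equation}

\step{Step 5: Conclusion.}

The sequence $\xi$ is driven by the Brownian motion of player $i+1$, who does not deviate. Its conditional law given $\sG_{t_l}$ is thus the conditional law under $Q$ given the first $l+1$ grid values. By \eqref{IC}, \eqref{jensen} and \eqref{omega},
\[
\E^{i,\beta}\Big[\sum_{k\ge l}\ell_k\,\Big|\,\sG_{t_l}\Big]\le v_h(t_l,\xi_l,\kappa)+Ch+\omega(h).
\]
We apply this on each event $\{\sigma=l\}$ and insert it in \eqref{Jlow2}. With $\bar J=\E_Q\sum_{k=0}^n\ell_k(\gamma)$, we find
\[
J^i(\beta;\alpha)\ge\bar J-C(h+\sqrt\delta)-\omega(h)-o(1).
\]
If nobody deviates, then with probability $1-o(1)$ the event $E$ holds and $S^i_n\le\delta$. In that case player $i$ follows rule (a) throughout, and \eqref{crowd} holds with $\tau=n$. Hence $J^i(\alpha)\le\bar J+Ch+o(1)$. The profile $\alpha$ is therefore an $\eta$-Nash equilibrium with
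\[
\eta=C(h+\sqrt\delta)+\omega(h)+o(1).
\]

Under $\Pb^\alpha$, with probability $1-o(1)$ the alarm is never raised. All but a fraction $o(1)$ of the paths $Y^j$ are then within $Ch$ of the linear interpolation of $\xi^j$. So $\E^\alpha W_1(\bQ^N,Q)\le Ch+o(1)$. Letting $h$ and $\delta$ tend to zero slowly enough with $N$, and using Lemma \ref{l:noise}, we conclude that $Q$ is attainable.
\end{proof}

\subsection{The sharp threshold}

\begin{thm}\label{t:weak}
Suppose that Assumptions \ref{a:main} hold and that $\kappa\ge\kappa_*$. Let $\alpha^N$ be $\eta_N$-Nash equilibria with $\eta_N\to0$. Then the laws of $\frac1N\sum_j\delta_{X^j}$ are tight, and every limit in law is a weak equilibrium.
\end{thm}

\begin{proof}
By Lemma \ref{l:noise} we may consider $\bQ^N$, which takes values in the compact set $\sP(\Gamma)$. Let $\bQ$ be a limit in law along a subsequence. By the law of large numbers, $\bQ\in\sQ$ almost surely. Lemma \ref{l:noise} and lower semicontinuity give
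\begin{equation}\label{lsc}
\E\int K_0(\gamma,\bQ)\,d\bQ(\gamma)\le\liminf\frac1N\sum_iJ^i(\alpha^N).
\end{equation}

It suffices to prove \eqref{weak} when $b(s,x,Q^s)=b_k(x,Q^{t_k})$ on $[t_k,t_{k+1})$ for some grid, with each $b_k$ bounded and Lipschitz. Here $\sP(\sC)$ carries the bounded-Lipschitz metric. Indeed, a general $b$ is approximated in $L^2(ds\otimes m_0\otimes\mathrm{Law}(\bQ))$ by its averages over the preceding grid interval. These averages are approximated by Lipschitz maps, which we project onto $A$. The right-hand side of \eqref{weak} is continuous along both approximations. For $b$ of this form, the function
\[
\Phi(x,Q)=K_0\Big(x+\int_0^{\cdot}b(s,x,Q^s)\,ds,\ Q\Big)
\]
is bounded, continuous in $Q$, and Lipschitz in $x$ uniformly in $Q$.

Fix $\theta\in(0,1)$, write $\alpha=\alpha^N$, and consider the deviations
\[
\beta^i_s=(1-\theta)\alpha^i_s+\theta\,b\big(s,X^i_0,(\bQ^N)^s\big).
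\]
Their energy is at most $\theta^2\kappa_*<\kappa$. By the Nash property and Lemma \ref{l:noise},
\[
J^i(\alpha)\le\E^\alpha\big[\Lambda^i\,\Phi(X^i_0,\bQ^N)\big]+C(1-\theta)+o(1).
\]
Partition $\operatorname{supp}m_0$ into finitely many Borel sets $B_l$ of diameter at most $\rho$. Freezing the first variable of $\Phi$ on each of them, we get
\[
\Big|\frac1N\sum_i(\Lambda^i-1)\Phi(X^i_0,\bQ^N)\Big|\le\|\Phi\|_\infty\sum_l\Big|\frac1N\sum_i\one_{B_l}(X^i_0)(\Lambda^i-1)\Big|+\mathrm{Lip}_x(\Phi)\,\frac\rho N\sum_i(\Lambda^i+1).
\]
By Lemma \ref{l:invisible}, and since $\rho$ is arbitrary, the expectation of the left-hand side tends to zero. Consequently,
\[
\limsup\frac1N\sum_iJ^i(\alpha^N)\le\E\int\Phi(x,\bQ)\,dm_0(x)+C(1-\theta).
\]
Together with \eqref{lsc}, this gives \eqref{weak} as $\theta\to1$.
\end{proof}

\begin{cor}
In addition, let $L(x,a,\mu)=L_0(x,a)+f(x,\mu)$, where $f$ is strictly monotone and $g$ is monotone in the sense of Lasry and Lions. Let $\bar Q$ be an MFG equilibrium. Then $\sup_tW_2(\frac1N\sum_j\delta_{X^j_t},m^{\bar Q}_t)\to0$ in probability.
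\end{cor}

\begin{proof}
The law $\bar Q$ is a mixture of images of $m_0$ under Borel maps from initial points to paths. So \eqref{weak} gives $\E\int K_0(\cdot,\bQ)\,d(\bQ-\bar Q)\le0$ for every limit $\bQ$. We also have $\int K_0(\cdot,\bar Q)\,d(\bar Q-\bQ)\le0$. In the sum of these two inequalities the terms with $L_0$ cancel, and monotonicity forces $m^{\bQ}=m^{\bar Q}$ almost surely.
\end{proof}

The constant $\kappa_*$ cannot be lowered, even when the mean field game is trivial.

\begin{prop}\label{p:sharp}
For every $A$ and $T$ there are data $m_0,L,g$ satisfying Assumptions \ref{a:main} with the following property. There is exactly one weak equilibrium, and for every $\kappa<\kappa_*$ a different law is attainable.
\end{prop}

\begin{proof}
Choose $a_\pm\in A$ with $|a_+-a_-|=D$, and set $y(t,x)=D^{-1}(a_+-a_-)\cdot(x-ta_-)$. A velocity $b\in A$ increases $y$ at a rate between $0$ and $|b-a_-|$, and this rate equals $D$ only for $b=a_+$. Take $m_0=\delta_0$, $L=0$ and
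\[
g(x,\mu)=-y(T,x)-\int y(T,\cdot)\,d\mu,
\]
where $y(T,\cdot)$ is truncated outside a ball that contains all paths of $\Gamma$. Against any flow, the constant velocity $a_+$ is the unique best response. So the weak equilibrium is unique. On reachable states, \eqref{wh} gives
\[
w_h(t,x,\mu)=-y(t,x)-D(T-t)-\int y(t,\cdot)\,d\mu.
\]

Let $\theta=T\min\{1/2,\,1-\sqrt{\kappa/\kappa_*}\}>0$. Let $Q=\delta_\gamma$, where $\gamma$ has velocity $a_-$ on $[0,\theta]$ and $a_+$ afterwards. Then $K_t(\gamma,Q)=-2D(T-\theta)$ for all $t$. For $t\ge\theta$ the path is optimal, and \eqref{IC} follows from $v\ge u$.

For a grid time $t<\theta$, choose $a=a_-$ at every step of \eqref{vh}. We obtain a grid time $s\ge t$ and a point $x$ such that $y(s,x)\le\min\{Ds,2\sqrt{\kappa T}\}$ and
\[
v_h(t,\gamma_t,\kappa)\ge-y(s,x)-D(T-s)-D(s-\theta)_+.
\]
If $s\le\theta$, the right-hand side is at least $-DT$. If $s>\theta$, it is at least $-2\sqrt{\kappa T}-D(T-\theta)$. By the choice of $\theta$, both numbers are at least $-2D(T-\theta)$. Hence $Q$ is a $\kappa$-equilibrium, and it is attainable by Theorem \ref{t:main}.
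\end{proof}

\begin{rmk}
The additional limits can be better for everyone than the MFG equilibrium. In the last example, replace $g$ by $-\frac12y(T,x)+\int y(T,\cdot)\,d\mu$. The velocity $a_+$ is still dominant, and gives each player the cost $DT/2$. If everybody uses $a_-$, the cost is $0$, while $w=D(T-t)/2$ along this flow. By \eqref{folk}, this social optimum is attainable whenever $\eps_N\log N\to0$.
\end{rmk}

\begin{rmk}[Exact equilibria]\label{r:exact}
The following game has a cost that involves two dates, so it lies outside Assumptions \ref{a:main}. It shows that the scale $1/\log N$ also matters for exact equilibria. Let $T=2$, $A=[-1,1]^2$, $m_0=\delta_0$ and $X^i=(U^i,V^i)$. Player $i$ pays
\[
U^i_1+3(U^i_1)_+(\Delta^i-1),\qquad \Delta^i=\frac1{N-1}\sum_{j\ne i}(V^j_2-V^j_1).
\]
Let every player use the drift $-1$ for $U$. For $V$, let him use the drift $1$ on $(1,2]$ if $\max_jU^j_1>0$, and the drift $0$ otherwise.

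Under any deviation of player $i$, we have $\E[\Delta^i\,|\,\sG_1]=1$ on $\{U^i_1>0\}$. His expected cost is therefore $\E\,U^i_1$, and the profile is an exact Nash equilibrium. The events $\{U^j_1>0\}$ are independent, with probability $e^{-(1+o(1))/(4\eps)}$.

If $\kappa>1/4$, one of these events occurs with high probability, and the limit is an MFG equilibrium. If $\kappa<1/4$, with high probability none occurs, and in the limit everybody moves with velocity $(-1,0)$. Against that flow, $U_1=1$ costs $-2$ while $U_1=-1$ costs $-1$. So the limit is not an MFG equilibrium.
\end{rmk}

\subsection{The Nash system}\label{ss:nash}
We finally take $A=\R^d$ and $L(x,a,\mu)=\frac12|a|^2+f(x,\mu)$. The functions $f$ and $g$ are bounded and Lipschitz on $\R^d\times\sP(\R^d)$, for the bounded-Lipschitz metric on measures. The law $m_0$ still has compact support. The Nash system is
\begin{equation}\label{nash}
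-\partial_tu^i-\eps\sum_{j}\Delta_ju^i+\frac12|D_iu^i|^2+\sum_{j\ne i}D_ju^j\cdot D_ju^i=f(x_i,m^{N,i}_x),\qquad u^i(T,x)=g(x_i,m^{N,i}_x).
\end{equation}
Weak equilibria are defined by \eqref{weak}, with $\Gamma$ replaced by the set of $H^1$ paths and with square integrable $b$. We set $K_0=+\infty$ on the other paths.

\begin{thm}\label{t:nash}
Let $\eps_N\to0$ and $\eps_N\log N\to\infty$. For each $N$, let $(u^i)_{i\le N}$ be a bounded classical solution of \eqref{nash} with bounded gradient, where the bounds may depend on $N$. Let $\alpha^i=-D_iu^i$. Then the laws of $\frac1N\sum_j\delta_{X^j}$ under $\Pb^\alpha$ are tight, and every limit in law is a weak equilibrium.
\end{thm}

\begin{proof}
For a bounded strategy $\beta$, It\^o's formula applied to $u^i(t,X_t)$ under $\Pb^{i,\beta}$ gives
\begin{equation}\label{verif}
J^i(\beta;\alpha)-J^i(\alpha)=\frac12\,\E^{i,\beta}\int_0^T|\beta_s-\alpha^i_s|^2\,ds.
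\end{equation}
Taking $\beta=0$, we get $J^i(\alpha)\le C$, and hence $\E^\alpha\int_0^T|\alpha^i|^2\le C$. So the laws of $\bQ^N$ are tight. Lemma \ref{l:noise} holds with the bounded-Lipschitz metric in place of $W_2$, by the same proof. Therefore \eqref{lsc} holds for every limit $\bQ$.

Take $b$ and $\Phi$ as in the proof of Theorem \ref{t:weak}, and set $\beta^i_s=b(s,X^i_0,(\bQ^N)^s)$. Since $b$ is bounded and $J^i(\alpha)\ge-C$, \eqref{verif} shows that the expected energy of $\beta^i$ under $\Pb^{i,\beta^i}$ is at most a constant $C_b$, independent of $N$.

Given $r>0$, let $\tilde\beta^i$ equal $\beta^i$ until its energy reaches $r$, and $\alpha^i$ afterwards. Let $\tilde\Lambda^i$ be the corresponding density. By Markov's inequality, $\E^\alpha|\Lambda^i-\tilde\Lambda^i|\le2C_b/r$. Since $\kappa=\infty$, Lemma \ref{l:invisible} applies to the $\tilde\beta^i$ for every $r$. Letting $r\to\infty$, we see that its conclusion also holds for the $\beta^i$. The proof of Theorem \ref{t:weak} now applies with $\theta=1$.
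\end{proof}

\end{document}
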